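\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Optimal transport onto Lipschitz domains]{Optimal transport onto Lipschitz
domains and singular sets of codimension less than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The optimal transport map between smooth densities on smooth domains in $\bR^n$
is known to be smooth outside a closed set of Hausdorff dimension at most $n-1$.
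We show that this fails for Lipschitz targets in every dimension $n\geq 3$. In
our example the source is the uniform measure on a box, the target is the part of
a box lying above a Lipschitz graph, and the target density is positive and
smooth up to the boundary. The closure of the discontinuity set of the optimal
map has Hausdorff dimension strictly larger than $n-1$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega$ and $\Omega^*$ be bounded domains in $\bR^n$, carrying smooth
densities $f$ and $g$ which have equal mass and are bounded away from zero and
infinity. By Brenier's theorem \cite{Br}, the optimal map for the quadratic cost
is the gradient of a convex function $u$, and it is characterized by
\begin{equation}\label{eq:OT}
 (\nabla u)_\#(f\,dx)=g\,dy .
\end{equation}
If $\Omega^*$ is convex, then $u$ is smooth in $\Omega$ \cite{Ca}. Otherwise
$\nabla u$ may jump. We will call
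$$ \Sigma=\Omega\cap\overline{\{x\in\Omega: u\text{ is not differentiable at }x\}} $$
the \emph{singular set}. It is contained in every relatively closed set outside
of which $u$ is $C^1$.

Figalli \cite{Fi} in the plane, and Figalli and Kim \cite{FK} in all dimensions,
proved that $u$ is smooth outside a closed null set (see \cite{DF15} for general
costs). De Philippis and Figalli \cite{DF14} asked for finer estimates on the
size of this set. The points of non-differentiability of a convex function lie on
countably many Lipschitz hypersurfaces \cite{Za}, so the question is really about
the points where the jumps accumulate. Recently Chen, Li, Li, Liu and Wu
\cite{CLLLW} proved that $\dim_H\Sigma\leq n-1$ when the two boundaries are
$C^\infty$. Polygonal and polyhedral targets have also been treated (see the
references in \cite{CLLLW}). McCann and Rakshit \cite{MR} bound the length of
$\Sigma$ for polygonal targets and ask which geometric assumptions on the target
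make $\mathcal H^{n-1}(\Sigma)$ finite.

A Lipschitz boundary has finite area, and Lipschitz domains include both smooth
domains and polygons. It is therefore natural to expect that the bound $n-1$
holds for this class. Our main theorem shows that it does not.

\begin{theorem}\label{thm:Main}
Let $n\geq 3$. There are open boxes $\Omega,R\subset\bR^n$, a Lipschitz function
$\gamma$ on $\bR^{n-1}$ whose graph misses the top and bottom of $R$, and
$g\in C^\infty(\bR^n)$ with the following properties. The function $g$ is
positive on the closure of the Lipschitz domain
$$ \Omega^*=\{y\in R: y_n>\gamma(y_1,\ldots,y_{n-1})\}, $$
it satisfies $\int_{\Omega^*}g=|\Omega|$, and the optimal map from $dx|_\Omega$
to $g\,dy|_{\Omega^*}$ satisfies
$$ \dim_H\Sigma>n-1 . $$
\end{theorem}

\begin{remark}
Replacing $u(x)$ by $u(x_1,\ldots,x_{n-1},tx_n)$ replaces $\gamma$ by $t\gamma$.
Hence the Lipschitz constant can be taken arbitrarily small.
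\end{remark}

\begin{corollary}\label{cor:Rect}
In the example of Theorem~\ref{thm:Main}, $\Sigma$ does not have $\sigma$-finite
$\mathcal H^{n-1}$-measure. The set of points at which $u$ is differentiable and
$\nabla u\in\partial\Omega^*$ has dimension larger than $n-1$.
\end{corollary}

It is known that a small Lipschitz deformation of a convex target can make the
optimal map discontinuous \cite{Jh}. Cantor-type singular sets for the
Monge--Amp\`ere equation were constructed by Mooney \cite{Mo} and adapted to
optimal transport in \cite{MR}. Those sets are unions of segments on which the
potential is affine, and their dimension does not exceed $n-1$. The mechanism
here is different. We construct $u$ first, in dimension three, and let
$\Omega^*$ be the image of its gradient. Two operations are repeated at smaller
and smaller scales near a surface across which $\nabla u$ jumps:
\begin{itemize}
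\item A \emph{comb} of parallel cracks is cut into the target. This multiplies
the area of the jump set by a large factor. However, the walls of the cracks are
steep, so repeating this step alone would destroy the Lipschitz bound.
\item The walls are corrugated in the direction along the edges of the cracks.
This \emph{concentrates} one second derivative of the dual potential on a small
set. On a fixed fraction of each wall, the affine normalization of the solution
then changes in a way that compensates for the steepness.
\end{itemize}
The two operations use different tangential directions, which is why we need
$n\geq3$. Both come from exact two-dimensional solutions, obtained by the
classical partial Legendre transform. We localize them by a Runge-type gluing
argument and a two-scale expansion, with errors that vanish to infinite order.
The lower bound on the dimension uses random translations of the cracks and the
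second moment method on trees, as in \cite{Ly}.

The excess over $n-1$ that we obtain is small. We do not determine its optimal
value, and we do not decide whether $g$ can be taken constant or $\gamma$ of
class $C^1$.

\subsection*{Outline}
Section~\ref{sec:Slits} gives a pointwise condition on the jump set which makes
the image of $\nabla u$ a Lipschitz epigraph. Section~\ref{sec:Gluing} contains
the gluing lemma. The two operations are constructed in Section~\ref{sec:Comb}
and Section~\ref{sec:Conc}, and combined into an inductive step in
Section~\ref{sec:Cells}. In Section~\ref{sec:Map} we pass to the limit. In
Section~\ref{sec:Dim} we estimate the dimension and prove
Theorem~\ref{thm:Main}.

\section{Slits and Lipschitz Graphs}\label{sec:Slits}
We work in $\bR^3$, with standard basis $\be_1,\be_2,\be_3$. All constructions
depend on a small parameter $\eps>0$, and we put
$$ \delta=\eps^{1/100},\qquad Q=[-1,1]^2\times[0,1]. $$
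Constants $C,c>0$ are independent of $\eps$ and of all other parameters. A family
of functions is \emph{moderate} if each of its derivatives is $O(\eps^{-N})$ for
some $N$. It is \emph{negligible} if each of its derivatives, including the
function itself, is $O(\eps^N)$ for every $N$.

A family of convex functions $U$ has \emph{negligible error} if
$1/\det D^2U-1$ is negligible as a function of $y=\nabla U$, on the set where $U$
is smooth. By the chain rule, this holds if $\det D^2U-1$ is negligible and $U$
is moderate wherever $\det D^2U\neq1$. Affine changes of variables whose linear
parts and their inverses are bounded by a power of $1/\eps$ preserve moderate and
negligible families.

Let $\bH=\{x_3>b_0\}$ be a half-space. We call a convex function $u$ on
$\overline\bH$ \emph{admissible} if $\nabla u-x$ is bounded and there are locally
finite families of closed Lipschitz surfaces (\emph{slits}) and of line segments
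or lines contained in them (\emph{edges}) such that:
\begin{itemize}
\item Off the slits, $u$ is smooth with $D^2u>0$. It is non-differentiable on a
dense subset of each slit.
\item Locally, the slits and finitely many planes cut $\bH$ into finitely many
Lipschitz domains. On the closure of each of these, $u$ is smooth away from the
edges.
\item Near an edge, $|D^2u|=O(|\log\dist(\cdot,\text{edge})|)$.
\end{itemize}
The complement of the slits is the \emph{regular set}. By convexity, $\nabla u$
is injective on it.

\begin{definition}
Let $\cC\subset\bR^3$ be a cone. An admissible function $u$ is
\emph{$\cC$-monotone} if
\begin{equation}\label{eq:Mono}
 \langle (D^2u)^{-1}e,\xi\rangle\geq0\qquad\text{for all } e\in\cC
\end{equation}
almost everywhere on $\partial\bH$ and on both sides of each slit. Here $\xi$ is
the normal pointing into the side on which $D^2u$ is evaluated.
\end{definition}

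Under a substitution $x=x_0+Az$, condition \eqref{eq:Mono} becomes the same
condition for the cone $A^T\cC$. It is unaffected by adding an affine function to
$u$ or multiplying $u$ by a positive number. We will use the cones
\begin{align*}
 \cC(\eps)&=\{e: |e_1|\leq\eps^{20}e_3,\ |e_2|\leq\eps^4e_3\},\\
 \cC'(\eps)&=\{e: |e_1|\leq3\eps^{17}e_3,\ |e_2|\leq3\eps^{-3}e_3\}.
\end{align*}

\begin{lemma}\label{lem:Piola}
Let $u$ be admissible and $\cC$-monotone, and let $G$ be the image of its regular
set under $\nabla u$. Then $\partial_e\chi_G\geq0$ in the sense of distributions
for every $e\in\cC$.
\end{lemma}
\begin{proof}
Let $0\leq\phi\in C_c^\infty(\bR^3)$. The rows of $\cof D^2u$ are divergence
free, so on the regular set
$$ (\partial_e\phi)(\nabla u)\det D^2u
 =\operatorname{div}\big(\phi(\nabla u)\,(\cof D^2u)\,e\big). $$
Remove the $t$-neighbourhood of the edges and apply the divergence theorem. The
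boundary of this neighbourhood contributes $O(t\log^2t)$. Letting $t\to0$ gives
$$ \int_G\partial_e\phi\,dy
 =-\sum\int\phi(\nabla u)\det D^2u\,\langle(D^2u)^{-1}e,\xi\rangle\,
 d\mathcal H^2\leq0, $$
where the sum runs over $\partial\bH$ and the sides of the slits.
\end{proof}

\section{Gluing Near a Flat Boundary}\label{sec:Gluing}
Unique continuation prevents us from gluing two different solutions of
$\det D^2U=1$ exactly. Near a boundary on which no condition is imposed, they can
be glued with negligible error. We begin with the linear problem. Let
$\mathcal D_m$ be the space of smooth functions on $\{x_3\geq-1\}$ all of whose
derivatives, including the function itself, are $O((1+|x|)^{-m})$.

\begin{lemma}\label{lem:Linear}
Fix $m$ and $M$. Let $\phi\in\mathcal D_{m+4}$, and let $P$ be a polynomial with
$\Delta P-\phi=O(|x|^{M-2})$ at the origin. Then there is $\psi\in\mathcal D_m$
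with $\Delta\psi=\phi$ and $\psi-P=O(|x|^M)$. It can be chosen to depend linearly
and continuously on $\phi$ and the coefficients of $P$.
\end{lemma}
\begin{proof}
Extend $\phi$ to $\bR^3$, with the same decay, by Seeley's operator \cite{Se}.
Subtract a function in $C_c^\infty(\{x_3<-1\})$ which has the same moments of
order less than $m$. Expanding the Newtonian kernel shows that the Newtonian
potential $\psi_0$ of the difference lies in $\mathcal D_m$.

The Taylor polynomial of $P-\psi_0$ of degree $M-1$ is harmonic. It remains to
realize it as the jet of a rapidly decaying harmonic function. Write
$x=(x',x_3)$ and consider
$$ \int_{\bR^2}e^{i\zeta\cdot x'-|\zeta|x_3}\,\vartheta(\zeta)\,d\zeta,
 \qquad\vartheta\in C_c^\infty(\bR^2\setminus\{0\}). $$
This function is harmonic and belongs to every $\mathcal D_m$. Its jet at the
origin is determined by the numbers $\int\zeta^\alpha\vartheta$ and
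$\int\zeta^\alpha|\zeta|\vartheta$. Since the functions $\zeta^\alpha$ and
$\zeta^\alpha|\zeta|$ are linearly independent, finitely many of these numbers
can be prescribed at will. Taking the real part finishes the proof.
\end{proof}

\begin{lemma}\label{lem:Glue}
Fix constants $C_j$, $j\geq3$. Let $0<\mu\leq\eps$ and $|c_0|\leq\mu$, and let
$\Pi$ be the part of the closed unit ball where $x_3\geq0$, or the part where
$x_3\geq-\delta$. Assume that $U$ is smooth on $\Pi$ and
$$ \det D^2U=1,\qquad U=\tfrac12|x|^2+O(|x|^3),\qquad
 |D^jU|\leq C_j\mu^{j-2}\quad(j\geq3). $$
Then, for small $\eps$, there is a smooth $\psi$ on $\Pi$, vanishing for
$|x|\geq1/2$, such that $U+\psi$ has negligible error and
$$ U+\psi=\tfrac12|x|^2+c_0\ \text{ for }|x|\leq\delta,\qquad
 \|\psi\|_{C^2}\leq\delta^{-2}\mu. $$
\end{lemma}
\begin{proof}
Replace $U$ by $\delta^{-1}U(\delta^{1/2}x)$ and put $\nu=\mu/\delta$. The domain
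now lies in $\{|x|\leq\delta^{-1/2},\ x_3\geq-1\}$, where
$\nu(1+|x|)\leq\eps^{1/2}$. The Taylor series of $U$ is
$\frac12|x|^2+\sum_{j\geq1}\nu^jP_j$, with $P_j$ homogeneous of degree $j+2$ and
with coefficients bounded in terms of $C_{j+2}$.

For functions $R_j$, the vanishing of the coefficient of $\nu^j$ in
$\det(I+\sum\nu^iD^2R_i)$ is an equation
\begin{equation}\label{eq:Rec}
 \Delta R_j=\mathcal N_j(R_1,\ldots,R_{j-1}),
\end{equation}
where $\mathcal N_j$ is a polynomial in second derivatives with no constant term.
By homogeneity, the $P_j$ satisfy \eqref{eq:Rec}.

Fix a large $M$. We construct $\psi_1,\ldots,\psi_M\in\mathcal D_M$ such that
$R_j=P_j+\psi_j$ satisfy \eqref{eq:Rec} and, at the origin,
$$ R_1=c_0/\mu+O(|x|^M),\qquad R_j=O(|x|^M)\quad(j\geq2). $$
At step $j$ we have to solve $\Delta\psi_j=\mathcal N_j(R)-\mathcal N_j(P)$.
Every term on the right contains a derivative of some $\psi_i$ with $i<j$, and
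the right hand side is $-\Delta P_j+O(|x|^{M-2})$ at the origin. Thus
Lemma~\ref{lem:Linear} applies. Each step loses a bounded amount of decay, so we
start with $\psi_1\in\mathcal D_m$ for $m$ large in terms of $M$.

Let $U'=U+\chi\sum_{j\leq M}\nu^j\psi_j$, where $\chi$ is a cutoff equal to one
for $|x|\leq\delta^{-1/2}/4$ and to zero for $|x|\geq\delta^{-1/2}/2$. Then
interpolate, with a cutoff in $\delta^{1/2}\leq|x|\leq2\delta^{1/2}$, between
$\frac12|x|^2+c_0/\delta$ on the inside and $U'$ on the outside. The determinant
of the Hessian of the result differs from one for three reasons:
\begin{itemize}
\item the omitted orders, which are $O((\nu(1+|x|))^{M+1}(1+|x|)^2)$;
\item the outer cutoff, which acts where $\psi_j=O(\delta^{M/2})$;
\item the inner cutoff, which acts where the $R_j$ are constant up to
$O(|x|^M)$.
\end{itemize}
So the derivatives of order $m$ of the difference are bounded by
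$C_{M,m}\eps^{(M-m-2)/200}$. The total change in $U$ has $C^2$ norm at most
$C_M\nu$, and its derivatives of order $m$ are at most $C_{M,m}\eps^{-m}$. Now
let $M=M(\eps)$ tend to infinity so slowly that $C_M$, and $C_{M,m}$ for
$m\leq M$, are at most $1/\delta$. Scaling back proves the lemma.
\end{proof}

\section{The Comb}\label{sec:Comb}
Put $p=\eps^3$. For a function $E(a,b)$ of two variables we write
$$ \hat E(x_1,a,b)=\tfrac12x_1^2+E(a,b). $$

\begin{lemma}\label{lem:Comb}
There is a convex function $E$ on $\{b\geq-\eps^{-2}\}$ such that
$E_0=E-\frac12(a^2+b^2)$ is even and $1$-periodic in $a$, and the following hold.
\begin{enumerate}
\item Off the \emph{cracks} $\{a\in\bZ,\ b\leq-p/12\}$, $E$ is smooth and
$\det D^2E=1$. It is smooth up to each side of a crack, except at the tip, where
$D^2E$ grows at most logarithmically. Its gradient jumps across the cracks.
\item $|\nabla E_0|\leq C/\eps$, and $E_0$ is negligible on $\{b\geq1/(2\eps)\}$.
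\item $\hat E$ satisfies \eqref{eq:Mono} for $\cC(\eps)$ along the cracks.
Moreover, $T=(D^2\hat E)^{-1}$ satisfies $T_{33}\geq c|T|$ everywhere.
\item On $\{0\leq a\leq1/2,\ -4/\eps\leq b\leq-1/(4\eps)\}$, each derivative of
$E$ of order at least two is bounded. On the side $a=0$ of this set we have
$c\eps^2\leq E_a\leq C\eps^2$ and
\begin{equation}\label{eq:CombHess}
 D^2E=W\,da^2+W^{-1}(db-p\,da)^2,\qquad W=1+O(\eps^2).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t_-=\max(-t,0)$, and let $\beta(a)$ be the $1$-periodic function equal to
$a^2-a+1/6$ on $[0,1]$. Set
$$ \Gamma(a,t)=\tfrac13t_-^3-t_-\beta(a)
 -\sum_{m\neq0}\frac{e^{2\pi ima-2\pi|m||t|}}{|2\pi m|^3}. $$
Since $\beta=\sum_{m\neq0}2(2\pi m)^{-2}e^{2\pi ima}$, a computation on each
Fourier mode gives $\Delta\Gamma=2t_-\sum_{j\in\bZ}\delta_{a=j}$. So $\Gamma$ is
harmonic off the rays $\{a\in\bZ,\ t\leq0\}$, and $\Gamma_a(0^+,t)=t_-$. Summing
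the series, we find that $\Gamma_{at}$ is bounded, that $\Gamma_t(0,0)=1/12$, and
that
$$ \Gamma_{tt}=2t_-+\pi^{-1}\log|1-e^{2\pi(ia-|t|)}|. $$

Let $L=\frac12(a^2-t^2)+p\Gamma$ and $W=-L_{tt}$. Then $W\geq1/2$ for
$t\geq-2\eps^{-2}$, and $W=L_{aa}$ off the rays. Hence $b=-L_t(a,t)$ can be
solved for $t$ when $b\geq-\eps^{-2}$, and we define $E(a,b)=bt+L(a,t)$. We have
$\nabla E=(L_a,t)$ and
$$ D^2E=W\,da^2+W^{-1}(db+L_{at}\,da)^2 . $$
Thus $D^2E>0$ and $\det D^2E=1$ off the cracks. Across a crack $E_a$ jumps by
$2pt_-\geq0$, so $E$ is convex. The remaining claims in (1), (2) and (4) follow
from the formula for $\Gamma$, noting that $L_{at}=-p$ on the side $a=0^+$ of the
crack.

For (3), the inverse of $D^2E$ has entries $1/W$, $-L_{at}/W$ and
$W+L_{at}^2/W$. This gives $T_{33}\geq W\geq c|T|$. On the side of a crack with
normal $\xi=\pm\be_2$ it gives
$\langle Te,\xi\rangle=(\pm e_2+pe_3)/W$, which is non-negative for
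$e\in\cC(\eps)$.
\end{proof}

\section{Concentration}\label{sec:Conc}
Put $\lambda=\eps^{16}$, $r=\lambda^5$ and $\varkappa=(1-\lambda)/(1+\lambda)$.
On $\{Y\geq0\}$ consider the harmonic function
$$ h(X,Y)=-2\sum_{m\geq1}m^{-2}\varkappa^me^{-mY}\cos mX . $$
The function $V=1+h_{XX}$ is a Poisson kernel, and $B=h_{XY}$ is a conjugate
Poisson kernel. In particular,
\begin{equation}\label{eq:Poisson}
 V\geq\lambda,\qquad|B|\leq1/\lambda,\qquad|D^mh|\leq C_m\lambda^{-m}e^{-Y},
\end{equation}
\begin{equation}\label{eq:Good}
 V\leq2\lambda\ \text{ and }\ |B|\leq1\qquad\text{if }Y=0\text{ and }\cos X\leq0.
\end{equation}

Let $H(\tau,s_2,s_3)$ be a function with $H_{\tau\tau}>0$. Its partial Legendre
transform is $\Psi(s)=s_1\tau-H$, where $s_1=H_\tau$. Write $s'=(s_2,s_3)$,
$J=-D^2_{s'}H$ and $\eta=\nabla_{s'}H_\tau$. Then
$\nabla\Psi=(\tau,-\nabla_{s'}H)$ and
\begin{equation}\label{eq:PL}
 D^2\Psi=H_{\tau\tau}^{-1}(ds_1-\eta\cdot ds')^2+J(ds',ds'),\qquad
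 \det D^2\Psi=\det J/H_{\tau\tau}.
\end{equation}
In particular, the transform of
$$ H^0=\tfrac12(\tau^2-s_2^2-s_3^2)+r^2h(\tau/r,s_3/r) $$
is an exact solution of $\det D^2\Psi=1$. The next lemma localizes it.

\begin{lemma}\label{lem:Conc}
There is a smooth function $\Psi$ on $Q$, with $D^2\Psi>0$ and negligible error,
such that:
\begin{enumerate}
\item $\Psi=\frac12|s|^2$ outside $\frac12Q$, and $|\nabla\Psi-s|\leq\lambda$.
\item $\Psi$ is the transform of $H^0$ where $|\tau|,|s_2|,s_3\leq1/4$.
\item $\Psi$ satisfies \eqref{eq:Mono} for $\cC'(\eps)$ on $\{s_3=0\}$, with
$\xi=\be_3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $0\leq\phi(\tau,s_2)\leq1$ be a cutoff which equals one near $[-1/4,1/4]^2$
and is supported in $(-1/2,1/2)^2$. With $X=\tau/r$ and $Y=s_3/r$, we look for
$$ H=\tfrac12(\tau^2-s_2^2-s_3^2)+r^2\sum_{j=0}^Mr^jh_j(\tau,s_2;X,Y),
 \qquad h_0=\phi h. $$
Expanding $H_{\tau\tau}=\det J$ in powers of $r$ gives, for $j\geq1$,
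\begin{multline*}
 (\partial_X^2+\partial_Y^2)h_j=-2\partial_X\partial_\tau h_{j-1}
 -(\partial_\tau^2+\partial_{s_2}^2)h_{j-2}\\
 +\sum_{i+i'=j-2}\big(\partial_{s_2}^2h_i\,\partial_Y^2h_{i'}
 -\partial_{s_2}\partial_Yh_i\,\partial_{s_2}\partial_Yh_{i'}\big),
\end{multline*}
where $h_{-1}=0$. We solve this for fixed $(\tau,s_2)$ among functions which are
$2\pi$-periodic in $X$. The mean in $X$ is found by integrating twice from
$Y=\infty$. For the remainder we impose zero boundary values at $Y=0$ and use the
Green function of the half-cylinder. On functions of mean zero, the $L^1$ norm in
$X$ of this kernel is $O(e^{-|Y-Y'|})$. So the solution operator preserves bounds
of the form $Ce^{-Y/2}$. Schauder estimates on balls and half-balls of radius
$\lambda$, together with \eqref{eq:Poisson}, now give by induction
$$ |D^m_{X,Y}D^l_{\tau,s_2}h_j|\leq C_{j,m,l}\,\lambda^{-j-m}e^{-Y/2}. $$
Also by induction, $h_j=0$ for $j\geq1$ wherever $\phi$ is locally constant.

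Cut off the sum in $1/4\leq s_3\leq1/2$, where it is exponentially small, and let
$M=M(\eps)$ tend to infinity slowly. Since $r/\lambda=\lambda^4$, the function
$H$ is moderate and $H_{\tau\tau}-\det J$ is negligible. Writing
$V_\phi=1+\phi h_{XX}\geq\lambda$, we have
$$ H_{\tau\tau}=V_\phi+O(\lambda^2),\quad
 J=\operatorname{diag}(1,V_\phi)+O(\lambda^2),\quad
 \eta=(0,\phi B)+O(\lambda^2). $$
By \eqref{eq:PL}, the transform $\Psi$ has positive Hessian and negligible error.
Claims (1) and (2) are immediate. Finally, \eqref{eq:PL} gives
$$ \det J\,\langle(D^2\Psi)^{-1}e,\be_3\rangle
 =J_{22}(e_3+e_1H_{\tau3})-J_{23}(e_2+e_1H_{\tau2}). $$
For $e\in\cC'(\eps)$ this equals $(1+O(\eps))e_3$, which proves (3).
\end{proof}

\section{Cells}\label{sec:Cells}
A cell is a region in which $u$ consists of two quadratic polynomials meeting
along a flat slit. The absolute constant $K$ in the following definition will be
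fixed in the proof of Lemma~\ref{lem:Site}.

\begin{definition}\label{def:Cell}
An \emph{$\eps$-cell} of $u$ for the cone $\cC$ is a set $\Phi(Q\cup SQ)$, given
together with an affine bijection $\Phi(z)=x_0+Az$ (the \emph{chart}), a linear
bijection $S$, a number $\kappa>0$ and an affine function $\ell$, such that:
\begin{enumerate}
\item $A\be_1$ is parallel to $\be_1$. The map $S$ fixes the plane $\{z_3=0\}$
pointwise and interchanges its two sides, and $\|S\|,\|S^{-1}\|\leq\eps^{-K}$.
\item Up to adding an affine function, $\kappa^{-1}u\circ\Phi$ equals
$q_+=\frac12|z|^2$ on $Q$ and $q_-=q_+-z_3\ell$ on $SQ$. The function
$q_-\circ S-q_+$ is affine, and $\det D^2u=1$ on both halves.
\item $1+10|\nabla\ell|\leq\ell(0)\leq\eps^{-K}$.
\item $A^T\cC\subset\cC(\eps)$ and $(AS)^T\cC\subset\cC(\eps)$.
\end{enumerate}
\end{definition}

We first show that the cracks of the comb can be made to carry many cells. Let
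$\rho=\eps^4$, and let $\eps'=\eps^{1+\theta}$ with $0<\theta\leq1/5$. A
\emph{site} is a point $(x_1^0,j,b^0)$ with $j\in\bZ$ and
$-3/\eps\leq b^0\leq-1/(2\eps)$.

\begin{lemma}\label{lem:Site}
There is a fixed power $d$ of $\eps$ with the following property. Given a site
and $\omega_3\in[0,1)$, we can change $\hat E$ within distance $3\rho$ of the
site, keeping convexity, the slit, and \eqref{eq:Mono} for $\cC(\eps)$, so that
the result has negligible error and contains a family of disjoint $\eps'$-cells
for $\cC(\eps)$. Their charts are the compositions of
\begin{align}
 (x_1-x_1^0,\ a-j,\ b-b^0)&=\tfrac12\rho\delta\,(\sqrt W s_1,\ s_3,\ Ws_2+ps_3),
 \label{eq:Chart1}\\
 (s_1-s_1^0,\ s_2-s_2^0,\ s_3)&=\tfrac12d\delta\,(Vz_1+Bz_3,\ \sqrt Vz_2,\ z_3).
 \label{eq:Chart2}
\end{align}
There is one cell for each pair
$$ \tau^0\in10d\bZ,\qquad s_2^0\in10d\sqrt\lambda\,(\bZ+\omega_3) $$
with $|\tau^0|,|s_2^0|\leq1/5$ and $\cos(\tau^0/r)\leq0$. Here $W$ is evaluated
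at the site, $V$ and $B$ are evaluated at $(\tau^0/r,0)$, and
$s_1^0=H^0_\tau(\tau^0,s_2^0,0)$.
\end{lemma}
\begin{proof}
Up to an affine function, $\hat E$ is symmetric under reflection in the plane
$a=j$. We make three changes on the side $a\geq j$, and add the reflected changes
on the other side. The result is continuous. Each change alters the gradient by
$O(\rho)$, while the jump across the crack is at least $c\eps^2$ by
Lemma~\ref{lem:Comb}(4). So the jump remains comparable to $\eps^2$, and
convexity is preserved.

\emph{Step 1.} Use the coordinates \eqref{eq:Chart1} without the factor
$\delta/2$. By Lemma~\ref{lem:Comb}(4), after subtracting an affine function and
dividing by $\rho^2W$, the function $\hat E$ satisfies the hypotheses of
Lemma~\ref{lem:Glue} with $\mu=\rho$. Apply that lemma with $c_0=0$. On the two
sides, the transpose of the coordinate change sends $e$ to a positive multiple of
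$$ (\sqrt We_1,\ We_3,\ \pm e_2+pe_3). $$
For $e\in\cC(\eps)$ this vector lies in $\cC'(\eps)$. The new Hessian is
$I+O(\eps^{3.9})$, and $|e|\leq4\eps^{-3}e_3$ on $\cC'(\eps)$, so \eqref{eq:Mono}
holds. In the coordinates \eqref{eq:Chart1}, the normalized function now equals
$\frac12|s|^2$ on $Q$.

\emph{Step 2.} Replace $\frac12|s|^2$ on $Q$ by the function $\Psi$ of
Lemma~\ref{lem:Conc}. By part (3) of that lemma, \eqref{eq:Mono} still holds.

\emph{Step 3.} Fix $(\tau^0,s_2^0)$, and use the coordinates \eqref{eq:Chart2}
without the factor $\delta/2$. By \eqref{eq:PL}, the Hessian of $\Psi$ at the
centre becomes $d^2V\cdot I$. Let $U$ be $\Psi/(d^2V)$ minus its affine part. We
have $H^0_{\tau\tau}\geq\lambda$ and
$|D^iH^0|\leq C_i(r\lambda)^{-i}$. By the implicit function theorem, the
transform of $H^0$ satisfies $|D^i\Psi|\leq C_i\eps^{-K_0i}$ for some $K_0$
independent of $i$. Hence, by \eqref{eq:Good},
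$$ |D^iU|\leq C_i\,(d\eps^{-3K_0-16})^{i-2}\qquad(i\geq3). $$
If $d$ is a sufficiently small power of $\eps$, then Lemma~\ref{lem:Glue} applies
with $\mu=\eps$ and $c_0=0$. Since $\partial_1U=(\tau-\tau^0)/d$, the half-ball
on which it acts lies in
$\{|\tau-\tau^0|\leq2d,\ |s_2-s_2^0|\leq2d\sqrt\lambda\}$. These half-balls are
therefore disjoint.

The transpose of \eqref{eq:Chart2} sends $e\in\cC'(\eps)$ to a positive multiple
of $e'=(Ve_1,\sqrt Ve_2,Be_1+e_3)$. By \eqref{eq:Poisson} and \eqref{eq:Good},
$$ |e_1'|\leq12\eps^{33}e_3',\qquad|e_2'|\leq9\eps^5e_3' . $$
So $e'\in\cC(\eps')$. The new Hessian is $I+O(\eps^{1/2})$, hence \eqref{eq:Mono}
holds once more.

The function is now quadratic on $\Phi(Q)$ and on its mirror image, where $\Phi$
is the composition of \eqref{eq:Chart1} and \eqref{eq:Chart2}. Let $S$ be the
reflection in $a=j$, expressed in this chart. We have verified (2) and (4) in
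Definition~\ref{def:Cell}, and $A\be_1$ is visibly parallel to $\be_1$. The
condition number of $A$ is at most $C/\lambda$. Thus
$\|S^{\pm1}\|\leq\lambda^{-2}$ and $|\nabla\ell|\leq C\lambda^{-4}$, whatever the
value of $d$. On the other hand, $\ell(0)$ is comparable to
$\eps^2/(\rho d\delta^2\lambda)$. We now fix the power $d\leq\eps r$, small
enough for Step 3 and for the first inequality in (3). We then fix $K$ so that
the upper bounds in (1) and (3) hold. Neither choice depends on $\theta$.
\end{proof}

Next we place a comb inside a cell. We do not cut it off in the lateral
directions. Instead, we put it just beyond the slit, where it is invisible, and
push part of the slit past it. Put
$$ \sigma=\eps^{4K+10}. $$
Let $\chi$ be a smooth function equal to one on $(-\infty,1/2]$ and to zero on
$[1,\infty)$.

\begin{lemma}\label{lem:Window}
Let $u$ be admissible and $\cC$-monotone, with an $\eps$-cell for $\cC$, and let
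$\omega_1\in[0,1)$. In the chart of the cell, put
\begin{equation}\label{eq:ab}
 a=z_2/\sigma-\omega_1,\qquad b=z_3/\sigma+1/\eps .
\end{equation}
Then $u$ can be changed on a compact subset of the interior of the cell, not
containing the point $z=(9/10,0,0)$, so that it remains admissible and
$\cC$-monotone and has negligible error in the chart. Moreover, on the box
$$ |z_1|,|z_2|\leq\delta/2,\qquad-3/\eps\leq b\leq0, $$
the new function $\kappa^{-1}u\circ\Phi$ equals $\sigma^2\hat E(z_1/\sigma,a,b)$
up to an affine function.
\end{lemma}
\begin{proof}
The slab $\{|z_1|,|z_2|\leq3/4,\ |z_3|\leq\sigma\eps^{-2}\}$ lies in the interior
of $Q\cup SQ$, and $|\ell-\ell(0)|\leq\ell(0)/5$ on it. On the slab, define
$$ w=\sigma^2\chi(\eps b)E_0(a,b),\qquad\tilde q_+=q_++w. $$
By Lemma~\ref{lem:Comb}, $\tilde q_+$ is convex with negligible error,
$|\nabla w|\leq C\sigma/\eps$, and $w=0$ for $z_3\geq0$.

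Apply Lemma~\ref{lem:Glue} to $U=\frac12|x|^2$ on
$\{|x|\leq1,\ x_3\geq-\delta\}$, with
$$ \mu=8\sigma\ell(0)/\eps,\qquad c_0=-\mu, $$
and put $\tilde q_-=q_-+\psi\circ S^{-1}$. This is also convex with negligible
error. Consider
$$ \Lambda=\tilde q_+-\tilde q_-=z_3\ell+w-\psi\circ S^{-1}. $$
The bounds in Definition~\ref{def:Cell} and the choice of $\sigma$ give, on the
slab,
\begin{equation}\label{eq:Lambda}
 |\nabla\Lambda-\ell\be_3|\leq\sigma^{1/2}=\eps^{2K+5}.
\end{equation}
Since $|\psi|\leq8\delta^{-2}\sigma\ell(0)/\eps$, the function $\Lambda$ is
positive on the top of the slab and negative on the bottom. So $\{\Lambda=0\}$ is
a Lipschitz graph. Where $|(z_1,z_2)|\geq3/5$ we have $\psi\circ S^{-1}=0$, and
$\Lambda$ has the sign of $z_3$.

Replace the old function by $\max(\tilde q_+,\tilde q_-)$ on the slab, and by
$\tilde q_-$ on the rest of $SQ$. The result is convex and admissible, and it is
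unchanged outside a compact set as in the statement. Its slits in the cell are
the graph $\{\Lambda=0\}$ and the parts of the cracks lying above this graph. On
the box in the statement, $\psi\circ S^{-1}=-\mu$ and $z_3\geq-4\sigma/\eps$. So
$\Lambda>0$ there, and the new function is $\tilde q_+$, as claimed.

It remains to check \eqref{eq:Mono}. On the cracks it follows from
Lemma~\ref{lem:Comb}(3) and Definition~\ref{def:Cell}(4). On the upper side of
the graph, both $e$ and $\xi$ make an angle $O(\eps)$ with $\be_3$, by
\eqref{eq:Lambda}. The inverse Hessian satisfies $T_{33}\geq c|T|$, so
$\langle Te,\xi\rangle\geq0$. On the lower side we use the chart $\Phi\circ S$.
There the Hessian is $I+O(\eps^{1/2})$. By \eqref{eq:Lambda} and the bounds on
$S$, the vectors $e$ and $\xi$ again make an angle $O(\eps)$ with $\be_3$.
\end{proof}

\section{The Transport Map}\label{sec:Map}
The number $\theta\in(0,1/5]$ will be fixed in Section~\ref{sec:Dim}. Let
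$\eps_0$ be sufficiently small, $\eps_{k+1}=\eps_k^{1+\theta}$ and
$\cC_0=\cC(\eps_0)$. Note that
\begin{equation}\label{eq:Prod}
 \prod_{i\leq j<k}\eps_j=(\eps_k/\eps_i)^{1/\theta}.
\end{equation}

On $\bH=\{x_3>-3/\eps_0\}$, and with $\eps=\eps_0$, define
$$ u_0(x)=\tfrac12|x|^2+\chi(\eps_0x_3)E_0(x_2,x_3). $$
By Lemma~\ref{lem:Comb}, this function is admissible and $\cC_0$-monotone. Apply
Lemma~\ref{lem:Site} at the site $(0,0,-1/\eps_0)$ and call the result $u_1$. We
choose one of its $\eps_1$-cells, the \emph{root}, as the only cell of generation
one.

Suppose that $u_k$ has been constructed, together with finitely many disjoint
$\eps_k$-cells for $\cC_0$, the cells of generation $k$. For each of them choose
$(\omega_1,\omega_2,\omega_3)\in[0,1)^3$. With $\eps=\eps_k$, apply
Lemma~\ref{lem:Window} to the cell. Then apply Lemma~\ref{lem:Site} at all sites
$(z_1/\sigma,j,b^0)$ of the new comb such that
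\begin{equation}\label{eq:Sites}
\begin{gathered}
 z_1/\sigma\in10\rho\bZ,\qquad b^0\in10\rho(\bZ+\omega_2),\\
 |z_1|,|z_2|\leq\delta/3,\qquad-2/\eps-1\leq b^0\leq-1/\eps+1 .
\end{gathered}
\end{equation}
These changes have disjoint supports. We obtain an admissible $\cC_0$-monotone
function $u_{k+1}$ and the cells of generation $k+1$. Each of these lies in the
slab of a cell of generation $k$, its \emph{parent}.

Let $Z_k$ be the union of the cells of generation $k$, and let $Z=\bigcap_kZ_k$.
The diameters of the cells and the volumes $|Z_k|$ tend to zero geometrically.
The charts \eqref{eq:Chart1}, \eqref{eq:Chart2} and \eqref{eq:ab}, and their
inverses, are bounded by fixed powers of $1/\eps$. So by \eqref{eq:Prod} there is
a constant $K_*$ such that every cell of generation $k$ satisfies
\begin{equation}\label{eq:Size}
 \|A^{\pm1}\|,\ \|(AS)^{\pm1}\|,\ \kappa^{\pm1}\leq\eps_k^{-K_*}.
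\end{equation}
The convex functions $u_k$ all agree outside the root, so they are uniformly
Lipschitz on it. Since $u_{k+1}=u_k$ outside $Z_k$, they converge uniformly to a
convex function $u$. Put
$$ \Omega=(-1,1)\times(-\tfrac12,\tfrac12)\times(-3/\eps_0,2/\eps_0). $$

\begin{lemma}\label{lem:Limit}
For every choice of the parameters $\omega$, the map $\nabla u$ transports
$dx|_\Omega$ to $g\,dy|_{\Omega^*}$, with $\Omega^*$ and $g$ as in
Theorem~\ref{thm:Main}. Its singular set contains $Z$.
\end{lemma}
\begin{proof}
In each cell, the point $z=(9/10,0,0)$ has a neighbourhood which is never changed
again, and $u$ is not differentiable at this point. Hence $Z$ lies in the closure
of the non-differentiability set. Near any point outside $Z$, the function $u$
equals some $u_k$. So this closure consists of $Z$ and the slits, it is a null
set, and $u$ is smooth with $D^2u>0$ on its complement.

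Let $G$ be the image of this complement under $\nabla u$, and let $G_k$ be the
image of the regular set of $u_k$ under $\nabla u_k$. Define $g$ on $G$ by
$$ g(\nabla u(x))=1/\det D^2u(x). $$
Before a cell is changed, the determinant in it is exactly one. After the change,
the error in a cell of generation $k$ is negligible in its chart, with
$\eps=\eps_k$. By \eqref{eq:Size} it is also negligible in the original
coordinates. Consequently $1/2\leq g\leq2$ when $\eps_0$ is small, and each
derivative of $g$ is bounded on $G$.

The symmetric difference of $G$ and $G_k$ has measure at most $4|Z_k|$. By
Lemma~\ref{lem:Piola}, $\partial_e\chi_G\geq0$ for all $e\in\cC_0$, and this cone
contains $\be_3$ in its interior. Moreover, $G$ contains $\{y_3>1/\eps_0\}$ and
is bounded from below in the direction $\be_3$. It follows that $G$ agrees, up to
a null set, with $\{y_3>\gamma(y_1,y_2)\}$ for a bounded Lipschitz function
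$\gamma\leq1/\eps_0$.

On the planes $x_1=\pm1$, $x_2=\pm1/2$ and $x_3=2/\eps_0$, the normal derivative
$\partial_iu$ equals $x_i$. By convexity along the coordinate lines, a regular
point lies in $\Omega$ if and only if its image lies in
$$ R=(-1,1)\times(-\tfrac12,\tfrac12)\times(\inf\gamma-1,2/\eps_0). $$
Thus \eqref{eq:OT} holds with $f=1$ and $\Omega^*=R\cap\{y_3>\gamma\}$, and
$\nabla u$ is the optimal map.

It remains to show that $g$ is smooth on $\overline{\Omega^*}$. Let
$v(y)=\sup_{x\in\Omega}(x\cdot y-u(x))$ be the potential of the inverse
transport. The target $\Omega$ of that transport is convex, and the densities are
bounded away from zero and infinity. Under these assumptions, Caffarelli's
theorem \cite{Ca} states that $v$ is $C^1$ and strictly convex in $\Omega^*$. By
invariance of domain, $O=\nabla v(\Omega^*)$ is an open subset of $\Omega$. By
strict convexity, $\partial u(\nabla v(y))=\{y\}$ for $y\in\Omega^*$. So $u$ is
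differentiable on $O$, which gives
\begin{equation}\label{eq:O}
 \nabla v(\Omega^*)\cap\Sigma=\emptyset,\qquad\Omega^*\subset G.
\end{equation}
Therefore $g$ is smooth on all of $\Omega^*$, with bounded derivatives. Since
$\Omega^*$ is a Lipschitz domain, Stein's extension theorem
\cite[Chapter~VI]{St} extends $g$ to a smooth function on $\bR^3$.
\end{proof}

\section{Dimension of the Singular Set}\label{sec:Dim}
We now choose the triples $(\omega_1,\omega_2,\omega_3)$ uniformly at random,
independently for different cells, and intersect $Z$ with lines parallel to
$\be_1$. By Definition~\ref{def:Cell}(1), the coordinates $z_2$ and $z_3$ of any
cell are constant along such a line. We call the line \emph{central} for an
$\eps$-cell if
$$ |z_2|\leq\delta/4,\qquad-3\sigma/\eps\leq z_3\leq-2\sigma/\eps . $$

\begin{lemma}\label{lem:Branch}
Assume $\theta(4K+10)\leq1/4$. There are a constant $K_1$, independent of
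$\theta$, and numbers $q_k$ and $N_k$ with
$$ q_k\geq\eps_k^{K_1},\qquad q_kN_k\geq\eps_k^{-1/2}, $$
such that the following holds. If a line is central for a cell of generation $k$,
then on an event of probability exactly $q_k$ for the triple of that cell, it is
central for $N_k$ specified children of the cell.
\end{lemma}
\begin{proof}
Let $\eps=\eps_k$, and let $\delta'$ and $\sigma'$ be the values of $\delta$ and
$\sigma$ for $\eps'=\eps_{k+1}$. In the coordinates \eqref{eq:ab}, the line has
$-2/\eps\leq b\leq-1/\eps$, and $a$ is uniformly distributed modulo one. We
impose three conditions in turn.
\begin{itemize}
\item For some $j\in\bZ$, the number $a-j$ lies in
$\frac14\rho d\delta^2[-3\sigma'/\eps',-2\sigma'/\eps']$. This condition on
$\omega_1$ has probability $\rho d\delta^2\sigma'/(4\eps')$.
\item For some $b^0\in10\rho(\bZ+\omega_2)$ we have
$|b-b^0-p(a-j)|\leq\rho\delta/40$. Given $\omega_1$, this has probability
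$\delta/200$. The sites with these values of $j$ and $b^0$ form a row in
\eqref{eq:Sites}, containing at least $c\delta/(\sigma\rho)$ sites. By
\eqref{eq:Chart1}, the line has the same coordinates $(s_2,s_3)$ at all of them,
and $|s_2|\leq1/10$.
\item For some $s_2^0\in10d\sqrt\lambda(\bZ+\omega_3)$ we have
$|s_2-s_2^0|\leq d\sqrt\lambda\,\delta\delta'/8$. Given $\omega_1$ and
$\omega_2$, this has probability $\delta\delta'/40$.
\end{itemize}
Suppose that all three conditions hold. By \eqref{eq:Chart2} and $V\geq\lambda$,
the line is central for every cell which belongs to a site of the row and has
this value of $s_2^0$. Each site carries at least $c/d$ such cells, since
$d\leq\eps r$. Let $N_k$ be their total number, and let $q_k$ be the product of
the three probabilities. Both numbers depend only on $k$, and $q_k$ is bounded
below by a fixed power of $\eps$. Since $\delta'\geq\delta^2$ and
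$\sigma'/\sigma=\sigma^\theta\geq\eps^{1/4}$,
$$ q_kN_k\geq c\,\delta^7\sigma^\theta/\eps\geq\eps^{-1/2}. \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Fix $\theta$ so small that Lemma~\ref{lem:Branch} applies and
$1/(2\theta)\geq K_1+1$. From now on, constants may depend on $\theta$ and
$\eps_0$.

Fix a line which is central for the root. Mark the root, and whenever the event
in Lemma~\ref{lem:Branch} occurs for a marked cell, mark the $N_k$ specified
children. The position of a cell depends only on the triples of its ancestors. So
the marked cells form a branching process in which, independently, a cell of
generation $k$ has $N_k$ children with probability $q_k$ and none otherwise. The
expected size of generation $k$ is $M_k=\prod_{1\leq j<k}q_jN_j$. By
\eqref{eq:Prod},
$$ M_k\geq c\,\eps_k^{-1/(2\theta)},\qquad\text{and hence}\qquad
 (q_kM_k)^{-1}\leq C\eps_k . $$

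For a marked cell $\mathsf c$, divide the number of its marked descendants in
generation $j$ by $M_j$. This is a non-negative martingale in $j$, and we let
$\mathfrak m(\mathsf c)$ be its limit. Adding up the variances of the increments
gives
\begin{equation}\label{eq:Second}
 \mathbb E\sum_{\mathsf c\text{ of generation }k}\mathfrak m(\mathsf c)^2
 \leq\frac1{M_k}+\sum_{j\geq k}\frac1{q_jM_j}\leq C\eps_k .
\end{equation}
In particular, the martingale of the root is bounded in $L^2$, so
$\mathbb E\,\mathfrak m(\text{root})=1$.

An infinite nested sequence of marked cells determines a point of $Z$ on the
line. The numbers $\mathfrak m(\mathsf c)$ are additive over children, so they
define a measure $\mathfrak m$ on these points. Suppose that two sequences first
differ in generation $k+1$, and use the chart of one of the two cells in that
generation. The part of the line with $|z_1|\leq3/4$ lies in this cell, and the
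corresponding limit point has $|z_1|\leq1/2$. The other limit point lies outside
the cell. By \eqref{eq:Size}, the two points are at distance at least
$\eps_{k+1}^{K_*}/4$. Together with \eqref{eq:Second}, this gives
$$ \mathbb E\iint|x-x'|^{-\alpha}\,d\mathfrak m(x)\,d\mathfrak m(x')
 \leq C\sum_k\eps_k^{1-\alpha K_*(1+\theta)}, $$
which is finite for $\alpha=1/(2K_*)$. So with positive probability $\mathfrak m$
is a non-zero measure of finite $\alpha$-energy. In that case the line meets $Z$
in a set of dimension at least $\alpha$ \cite[Chapter~8]{Ma}.

The lines which are central for the root form a set of positive area in the
$(x_2,x_3)$-plane. By Fubini's theorem, there is a choice of the parameters
$\omega$ for which a positive area of lines meet $Z$ in sets of dimension at
least $\alpha$. By the slicing inequality \cite[Theorem~7.7]{Ma}, if $s>0$ and
$\mathcal H^{2+s}(Z)=0$, then almost every line parallel to $\be_1$ meets $Z$ in
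an $\mathcal H^s$-null set. We conclude that
$$ \dim_HZ\geq2+\alpha . $$
In view of Lemma~\ref{lem:Limit}, this proves the theorem for $n=3$.

For $n>3$, multiply both domains by $(0,1)^{n-3}$, add $\frac12|x''|^2$ to $u$,
where $x''$ denotes the new variables, and relabel the coordinates. The singular
set contains $Z\times(0,1)^{n-3}$, which has dimension at least $n-1+\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Rect}]
The first claim is immediate. By \cite{Za}, the non-differentiability set of $u$
has dimension at most $n-1$. Hence the points of $\Sigma$ at which $u$ is
differentiable form a set of dimension larger than $n-1$. At such a point
$\nabla u\in\overline{\Omega^*}$, and \eqref{eq:O} rules out
$\nabla u\in\Omega^*$.
\end{proof}

\end{document}
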